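\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[breaklinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmmain}{Theorem \ref{thm:main}}
\newtheorem*{thmlarge}{Theorem \ref{thm:large}}
\newtheorem*{corsep}{Corollary \ref{cor:separable}}
\newtheorem*{corclass}{Corollary \ref{cor:classes}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ol}{\overline}
\numberwithin{equation}{section}

\title{Incoherence and fibering of large-by-free and related groups}
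\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be finitely generated and let $k\geq 2$. Kropholler and Walsh proved that $H\rtimes F_k$ is incoherent if $H$ does not algebraically fiber and the action fixes a non-zero character of $H$. We give a criterion that makes no assumption on the action: if $H\rtimes F_k$ is coherent, then every virtually solvable quotient of $H$ is virtually polycyclic. In particular $H\rtimes F_k$ is incoherent whenever $H$ is large. When $H$ is hyperbolic, virtually special, virtually solvable or a $3$-manifold group, we show that $H\rtimes F_k$ is coherent exactly when $H$ is virtually polycyclic.
\end{abstract}

\section{Introduction}

This paper relates the following two properties.

\begin{definition}
A group is {\em incoherent} if it has a finitely generated subgroup with no finite presentation, and {\em coherent} otherwise. A group is {\em large} if some subgroup of finite index maps onto $F_2$.
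\end{definition}

Let $H$ be finitely generated and $k\geq2$. The main theorem of Kropholler and Walsh \cite{KW} says that $G=H\rtimes F_k$ is incoherent under two hypotheses. The first is that $H$ does not {\em algebraically fiber}, that is, no epimorphism $H\to\ZZ$ has finitely generated kernel. The second is that $G$ has {\em excessive homology}, that is, $b_1(G)>k$. Equivalently, $F_k$ fixes a non-zero character $H\to\ZZ$. The second hypothesis can fail in every finite index subgroup of $G$, even when $H$ is free \cite{KVW2}. Our aim is a hypothesis on $H$ alone.

Two examples indicate what to expect. Let $F$ be a non-abelian free subgroup of $SL_2(\ZZ)$. The group $\ZZ^2\rtimes F$ is coherent, as is every (virtually polycyclic)-by-free group. Now let $F$ act on both factors of $H=\ZZ^2*\ZZ^2$. Again no non-zero character is fixed. But $H$ has the invariant quotient $(\ZZ/2)^2*(\ZZ/2)^2$, which is virtually free and on which $F$ acts through a finite group. This supplies invariant characters on a finite index subgroup, and $H\rtimes F$ is incoherent. We show that a suitable invariant quotient can be found in great generality.

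\begin{thmmain}
Let $H$ be a finitely generated normal subgroup of a group $G$, and suppose that $G/H$ contains $F_2$. If $H$ has a virtually solvable quotient that is not virtually polycyclic, then $G$ is incoherent. In particular, this holds if $H$ is large.
\end{thmmain}

The quotient in the statement need not be respected by the action. The theorem applies, for example, if $H$ has deficiency at least $2$ \cite{BP}, or if $H$ has a character whose kernel has infinitely generated abelianization. For subgroup separable $H$, it allows us to replace excessive homology in the theorem of \cite{KW} by the mere existence of a character.

\begin{corsep}
Let $H$ be finitely generated and subgroup separable, with $b_1(H)>0$. If $H$ does not algebraically fiber, then every group $H\rtimes F_k$ with $k\geq2$ is incoherent.
\end{corsep}

For several classes of fibers we obtain a complete answer.

\begin{corclass}
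Let $H$ be a finitely generated group that is virtually solvable, hyperbolic, the fundamental group of a compact $3$-manifold, or virtually a subgroup of a finitely generated Coxeter group (for instance, virtually special). Let $k\geq2$. Then $H\rtimes F_k$ is coherent if and only if $H$ is virtually polycyclic.
\end{corclass}

The central case is that of large $H$. There we recover excessive homology by shrinking the base, in general to a subgroup of infinite index.

\begin{thmlarge}
Let a non-abelian free group $F$ act on a finitely generated large group $H$. There are a finite index subgroup $H_0\leq H$, a rank two subgroup $F'\leq F$ preserving $H_0$, and an $F'$-invariant epimorphism $H_0\to\ZZ$ whose kernel is not finitely generated. Thus $H_0\rtimes F'$ has excessive homology, algebraically fibers, and is incoherent.
\end{thmlarge}

Earlier work without a homological hypothesis has concentrated on free and surface fibers. Wise, and independently Kropholler and Walsh, conjectured that $F_m\rtimes F_n$ is incoherent for $m,n\geq2$. This is a special case of Theorem \ref{thm:main}. It was proved in \cite{KW} for $m=2$ and for extensions that are hyperbolic and virtually special. See also \cite{FV} for surface bundles. The preprint \cite{KVW1} addresses free and surface fibers, but the conjecture is recorded as open in \cite{Ko}, and we use nothing from that preprint. Fisher, Linton and S\'anchez-Peralta \cite{FLS} proved that a two-dimensional virtually RFRS group with non-zero second $L^2$-Betti number is incoherent, which settles the virtually RFRS case of the conjecture.

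Our proof is a chain of reductions. Theorems of Hall and Roseblade on group rings reduce Theorem \ref{thm:main} to large groups. A large group virtually has an invariant limit group quotient, and the structure theory of limit groups leads to hyperbolic free-by-free and surface-by-free groups. We then need to know that these become virtually special when the generators of the base are replaced by suitable powers. Manning, Mj and Sageev \cite{MMS} cubulated certain surface-by-free groups, but we know of no published result in the generality required, so we include a proof. It builds on the cut-and-cross-join surfaces of Cooper, Long and Reid \cite{CLR} and the walls of Hagen and Wise \cite{HaW}.

Sections \ref{sec:background} and \ref{sec:hyperbolic} collect background, and Section \ref{sec:walls} contains the cubulation. We prove Theorem \ref{thm:large} in Section \ref{sec:large}. Section \ref{sec:main} contains Theorem \ref{thm:main}, its corollaries, and a description of the cases left open.

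\section{Background on fibering and incoherence}\label{sec:background}

The argument of \cite{KW} uses only one character of $H$. We record it in that form.

\begin{prop}[Kropholler--Walsh]\label{prop:KW}
Let a non-abelian free group $F$ act on a finitely generated group $H$. If some $F$-invariant character $\gamma\colon H\to\ZZ$ has a kernel $N$ that is not finitely generated, then $H\rtimes F$ is incoherent.
\end{prop}

\begin{proof}
Let $s_1,s_2$ belong to a basis of $F$ and put $G_i=H\rtimes\langle s_i\rangle$. Extend $\gamma$ to $G_i$ by sending $s_i$ to an integer $r$. As $r\to\infty$, the ray of this character tends to that of the character with kernel $H$. By openness of the Bieri--Neumann--Strebel invariant \cite{BNS}, its kernel $K_i$ is finitely generated for large $r$. Since $K_i\cap H=N$, the groups $K_1,K_2$ generate $K_1*_NK_2$ inside $G_1*_HG_2$. By a theorem of B.~Neumann, an amalgam of finitely generated groups over an infinitely generated group is not finitely presented.
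\end{proof}

The next lemma is a standard test for largeness. Part (2) is due to Baumslag \cite{Bau}.

\begin{lemma}\label{lem:largeness}
Let $H$ be finitely presented and not large, and let $N$ be the kernel of an epimorphism $H\to\ZZ$.
\begin{enumerate}
\item[(1)] Some finitely generated $E\leq N$ has the same image as $N$ in every finite quotient of $H$.
\item[(2)] $H_1(N;\FF_p)$ is finite for every prime $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{BS}, $H$ is an HNN extension of a finitely generated group $B$ over finitely generated subgroups $E,E'$, and $N$ is the normal closure of $B$. In a finite quotient, the images $\ol E$ and $\ol{E'}$ have the same order. If they were proper in $\ol B$, then $H$ would map onto an HNN extension of $\ol B$ that is virtually non-abelian free. So both equal $\ol B$, which is therefore normal and equal to $\ol N$. This proves (1).

If the finitely generated $\FF_p[t^{\pm1}]$-module $H_1(N;\FF_p)$ were infinite, it would have a free summand. For every $m$, the group $H$ would then map onto $\ZZ/p\wr\ZZ/m$, with $N$ mapping onto $(\ZZ/p)^m$. This contradicts (1).
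\end{proof}

\section{Background on hyperbolic extensions}\label{sec:hyperbolic}

In this section and the next, $H$ is a non-abelian free group of finite rank or the fundamental group of a closed orientable hyperbolic surface.

\begin{definition}
Let $F$ be free on $s_1,s_2$. We call $G=H\rtimes F$ {\em admissible} if $H\rtimes F'$ is hyperbolic for every finitely generated $F'\leq F$, and every finitely generated subgroup of infinite index in $H$ is quasiconvex in $G$.
\end{definition}

\begin{theorem}\label{thm:admissible}
Suppose that a non-abelian free subgroup of $\Out(H)$ contains a pseudo-Anosov element (in the surface case) or an atoroidal fully irreducible element (in the free case). Then it has a rank two subgroup $F$ such that $H\rtimes F$ is admissible.
\end{theorem}

\begin{proof}
In the surface case, high powers of two independent pseudo-Anosov elements generate a convex cocompact free group, and such groups have hyperbolic extensions \cite{FM}.

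In the free case there is a rank two subgroup whose non-trivial elements are all atoroidal and fully irreducible \cite[Corollary 6.3]{KL}. These elements are loxodromic and WPD on the free factor complex \cite{BF}, so a further rank two subgroup quasi-isometrically embeds in that complex. A purely atoroidal group with this property has hyperbolic extension \cite[Theorem 1.1]{DT1}.

In both cases the properties used pass to finitely generated subgroups. The quasiconvexity statement is \cite[Theorem 1.1]{MjR}; see also \cite{DKL,DT2}.
\end{proof}

A subgroup $W$ of a finitely generated group $\Gamma$ has {\em codimension one} if there is a $W$-invariant set $A\subset\Gamma$ whose coboundary in the Cayley graph consists of finitely many $W$-orbits of edges, and such that neither $A$ nor its complement lies in a bounded neighborhood of $W$. The next proof follows the treatment of $3$-manifolds in the introduction of \cite{GM}.

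\begin{lemma}\label{lem:onewall}
Let $G=H\rtimes F$ be admissible, and let $G'=H\rtimes F'$ with $F'\leq F$ finitely generated. If $G'$ has a quasiconvex subgroup of codimension one, then $G'$ is virtually special.
\end{lemma}

\begin{proof}
By \cite{Sag1,Sag2}, $G'$ acts cocompactly on a CAT(0) cube complex, with no global fixed point and with quasiconvex hyperplane stabilizers. By \cite[Theorems A and D]{GM}, the cell stabilizers are quasiconvex, and $G'$ is virtually special provided that they are.

A cell stabilizer $M$ has infinite index, so its limit set is a proper subset of $\partial G'$. Since $H$ has full limit set, $M\cap H$ has infinite index in $H$. Realize $M\to F'$ by a map from a finite presentation complex to a rose, transverse to the midpoints of the edges. Cutting along the preimages of the midpoints splits $M$ as a finite graph of groups whose vertex and edge groups are finitely generated subgroups of $M\cap H$. These groups are free. They are undistorted in $G$, hence quasiconvex in $M$. So $M$ is virtually special by the quasiconvex hierarchy theorem \cite[Theorem 13.3]{Wise}.
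\end{proof}

We use two standard facts about a hyperbolic group $\Gamma$ and its compactification $\ol\Gamma=\Gamma\cup\partial\Gamma$. We write $\Lambda$ for limit sets.
\begin{enumerate}
\item[(B1)] If $g_n\to z\in\partial\Gamma$ and $g_n^{-1}\to z'$, then the maps $g_n$ converge to the constant $z$ uniformly on compact subsets of $\ol\Gamma\smallsetminus\{z'\}$.
\item[(B2)] A quasiconvex subgroup $C$ acts properly and cocompactly on $\ol\Gamma\smallsetminus\Lambda C$. If $C'$ is also quasiconvex and the $g_n$ are shortest representatives of distinct double cosets $Cg_nC'$, then along a subsequence $g_n\to z\in\partial\Gamma\smallsetminus\Lambda C$ and $g_n^{-1}\to z'\in\partial\Gamma\smallsetminus\Lambda C'$.
\end{enumerate}
If $G$ is admissible, the inclusion of $H$ extends to a continuous Cannon--Thurston map $\pi\colon\ol H\to\ol G$ \cite{Mit}. Conjugation gives an action of $G$ on $\partial H$, and $\pi|_{\partial H}$ is $G$-equivariant.

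\section{Walls in hyperbolic $H$-by-free groups}\label{sec:walls}

\begin{theorem}\label{thm:cube}
Let $G=H\rtimes\langle s_1,s_2\rangle$ be admissible. Then $H\rtimes\langle s_1^{n_1},s_2^{n_2}\rangle$ is virtually special for some $n_1,n_2\geq1$.
\end{theorem}

In the surface case the idea is as follows. For each $i$, we cut a finite cover of the surface along disjoint lifts of a curve and of its image under $s_i^{n_i}$. We then glue the resulting regions together along the curves. The covers are chosen so that the four regions glued to one curve leave it in four different directions in $G$, which makes the union quasiconvex.

\subsection{Walls and sections}

Let $X$ be the Cayley tree of $H$ or the hyperbolic plane. Let $\ell\subset X$ be the midpoint of an edge or a lift of a non-separating simple closed geodesic, and let $C$ be its stabilizer in $H$. The translates of $\ell$ cut $X$ into {\em pieces}, which $H$ permutes transitively. The stabilizer of a piece acts cocompactly on its closure. It is infinite, finitely generated and of infinite index in $H$, so it is quasiconvex in $G$.

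Put $\Omega=\ol G\smallsetminus\Lambda C$. The group $G$ is torsion-free and $C$ is trivial or maximal cyclic in $G$, so distinct cosets $gC$ have disjoint closures in $\ol G$. Also $\pi^{-1}(\Lambda C)=\partial\ell$. Indeed, if $1\neq c\in C$ and $x\in\partial H\smallsetminus\partial\ell$, then $c^{j}\pi(x)$ has different limits as $j\to\pm\infty$, so $c$ does not fix $\pi(x)$.

The {\em level} of $g\in G$ is its image in $F$. For $q\in F$ let $X_q=qH\times_HX$, a copy of $X$. The group $G$ acts on the disjoint union of these fibers. We identify $G$ with the orbit of a point of $X_1=X$ that lies on no translate of $\ell$, and we identify $\partial X_q$ with $\partial H$ by $(g,x)\mapsto gx$. A {\em direction} is one of the four elements $s_i^{\pm1}$. Right multiplication by a direction $e$ gives a quasi-isometry $X_q\to X_{qe}$, with uniform constants, which induces the identity on $\partial H$.

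Let $X^0,X^1$ be the components of $X\smallsetminus\ell$. Put $D_i=H\cap X^i$ and $S_i=\partial X^i\smallsetminus\partial\ell$, where $\partial$ denotes the ideal boundary. The sets $S_i$ are open in $\partial H$.

\begin{definition}
A {\em wall} is a coset $w=gC$. We put $\ell_w=g\ell$. The {\em half-spaces} of $w$ are $gD_0,gD_1\subset G$, and the corresponding {\em sides} are $gS_0,gS_1\subset\partial H$. If $w$ has level $q$, its {\em far} half-space is the one not containing $q$, and its {\em far side} is the corresponding side. Two walls {\em cross} if each side of one meets each side of the other.
\end{definition}

Walls of the same level do not cross. Distinct walls have distinct pairs of sides. This is clear for walls of the same level, and in the surface case the endpoints already differ. In the free case, suppose that $g\notin H$ preserves $\{S_0,S_1\}$. Then $g$ permutes the sides of the walls of level $1$, so it acts on their dual tree. Some element of $Hg$ then normalizes the stabilizer of a piece. This is impossible, since an infinite quasiconvex subgroup has finite index in its normalizer.

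Fix $r$ such that $X$, $X^i$ and $\ell$ lie within distance $r-1$ of $H$, $D_i$ and $C$ respectively. An element of $G$ is {\em near} a subset of its fiber if it is within distance $r$ of it in that fiber. A {\em $K$-section} is a sequence in $G$ with steps of length at most $K$ whose levels are the consecutive vertices of a geodesic in the Cayley tree of $F$. For fixed $K$ these are uniform quasigeodesics. Our use of them is modeled on \cite{Mit}.

\begin{lemma}\label{lem:sections}
There is a constant $K\geq1$ with the following properties.
\begin{enumerate}
\item[(1)] Let $x,y\in\partial H$. If $g$ is near the line $(x,y)$ or the ray $[q,x)$ of $X_q$, then a $K$-section joins $g$ to an element of $H$ near the line $(x,y)$ or the ray $[1,x)$ of $X$, respectively.
\item[(2)] If a wall $w$ of level $q\neq1$ is not joined to $C$ by a $K$-section, then its far side is properly contained in $S_0$ or $S_1$. In particular $w$ does not cross $C$.
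\item[(3)] If $h_n\in H$ converge to $x\in\partial H$ and $g_n$ is joined to $h_n$ by a $K$-section, then $g_n\to\pi(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider two geodesics in adjacent fibers whose corresponding endpoints are equal ideal points or elements at bounded distance in $G$. By the Morse lemma, an element near the first is at bounded distance in $G$ from an element near the second. Iterating this gives (1).

For (2), note that $H$, $D_0$ and $D_1$ are each connected by chains with steps of length at most $2r$ in $X$. Call $p\in qH$ a {\em frontier point} if it is within $2r$ of both $D_0q$ and $D_1q$ in $X_q$. Using such chains, we see that a frontier point is at bounded distance from a frontier point of each adjacent level. Frontier points of level $1$ are within $2r$ of $\ell$.

Suppose that the far half-space of $w$ meets both $D_0q$ and $D_1q$. Then it contains a frontier point $p$. The segment $[q,p]$ meets $\ell_w$, so some element of $w$ is near it. Move $q$ to $1$, and $p$ to a frontier point $p_0\in H$, one level at a time. The first paragraph gives a section, with uniformly bounded steps, from $w$ to an element near $[1,p_0]$. This segment lies in a bounded neighborhood of $\ell$, so for large $K$ we obtain a $K$-section from $w$ to $C$. If there is no such section, the far half-space therefore lies in some $D_iq$, and the far side lies in $S_i$. The inclusion is proper because $w\neq C$.

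For (3), a section from $h_n$ that enters a given ball about $1$ does so within a bounded number of steps, which bounds the length of $h_n$. So these uniform quasigeodesics eventually miss every ball, and $g_n$ has the same limit in $\ol G$ as $h_n$.
\end{proof}

From now on, {\em section} means $K$-section. For a direction $e$, consider the infinite sections that start in $C$ and have levels $1,e,e^2,\dots$. Let $V_e\subset G$ be the set of their terms and $Y_e\subset\partial G$ the set of their endpoints.

Along any geodesic ray to a point of $HY_e$, the levels tend to $e^\infty\in\partial F$. So the four sets $Y_e$ are disjoint, and $HY_e$ misses the limit set of every finitely generated subgroup of infinite index in $H$. In particular $HY_e\subset\Omega$, and no non-trivial element of $H$ fixes a point of $Y_e$. The sections starting at $1$, together with their endpoints, form a compact subset of $\Omega$. By (B2), the sets $Y_e$ and $V_e\cup Y_e$ are closed in $\Omega$.

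\begin{lemma}\label{lem:shield}
Let $O$ be an open neighborhood of $Y_e$ in $\Omega$, and let $x\in\partial H$ satisfy $\pi(x)\in\Omega\smallsetminus Y_e$. Then $x$ has a neighborhood $N$ with the following property. Given an infinite set of positive integers and finitely many $C$-orbits in $\partial G$, there are elements $u_n\in He^n$, for $n$ in an infinite subset of the given set, such that:
\begin{enumerate}
\item[(1)] $u_n\to z\in O$ and $u_n^{-1}\to z'\in Y_{e^{-1}}$, where $z,z'$ lie outside the given orbits;
\item[(2)] the wall $u_nC$ misses $V_e$, and its far side contains $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a compact neighborhood $P$ of $\pi(x)$ in $\Omega$ that misses $V_e\cup Y_e$. By Lemma \ref{lem:sections}(1) and (3), $x$ has a neighborhood $N$ such that $P$ contains every element of $G$ that is near a line $(x,x')$ of its fiber with $x'\in N$. Hence, if a wall misses $P$ and one of its sides contains $x$, then that side contains $N$.

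We now pass to subsequences freely. Let $\rho_n$ be the ray $[e^n,x)$ in $X_{e^n}$. We first observe:
\begin{itemize}
\item[$(*)$] If $p_n$ is near $\rho_n$ and $p_n\to z\neq\pi(x)$, then $z\in HY_e$, and every accumulation point of $p_n^{-1}$ lies in $Y_{e^{-1}}$.
\end{itemize}
Indeed, a section joins $p_n$ to some $h_n\in H$ near $[1,x)$. The $h_n$ are bounded by Lemma \ref{lem:sections}(3). Translating the sections by $h_n^{-1}$ gives the first claim, and translating by $p_n^{-1}$ gives the second.

Let $J_n\subset\ol G$ consist of $\pi(x)$ and the elements near $\rho_n$. These elements have length at least $n$, are connected by chains with bounded steps, and accumulate only at $\pi(x)$. So a Hausdorff limit $J$ of the compact sets $J_n$ is a connected subset of $\partial G$. It contains $\lim e^n\in Y_e$ and $\pi(x)$, and it lies in $\Omega$ by $(*)$. The sets $J\cap Y_e$ and $J\smallsetminus(O\smallsetminus P)$ are disjoint, closed and non-empty. The complement of their union in the continuum $J$ is therefore uncountable. Choose $z$ in this complement and outside the given orbits, and choose $p_n$ near $\rho_n$ with $p_n\to z$.

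We may assume that $p_n^{-1}\to y\in Y_{e^{-1}}$, and that $p_n^{-1}\rho_n$ converges to a ray or line $\rho$ in $X$, with forward endpoint $x_\infty=\lim p_n^{-1}x$. By (B1),
\[
\pi(x_\infty)=\lim p_n^{-1}\pi(x)=y .
\]
Since $y$ is not in the limit set of the stabilizer of a piece, $\rho$ passes through infinitely many distinct translates $h_j\ell$, from one side to the other. Choose $h_j\in H$ within $r-1$ of the intersection point. The stabilizer of $y$ in $H$ is trivial, so the points $h_j^{-1}y$ lie in distinct $C$-orbits. Fix $j$ such that $z'=h_j^{-1}y$ is outside the given orbits, and put $u_n=p_nh_j$.

Then $u_n\to z$ and $u_n^{-1}\to z'$. For large $n$ the element $u_n$ is near $\rho_n$, so $z'\in Y_{e^{-1}}$ by $(*)$. Also $\rho_n$ passes through $u_n\ell$, so $x$ lies in the far side of $u_nC$. As $z'\notin\Lambda C$, the walls $u_nC$ converge to $z$ by (B1). For large $n$ they miss $V_e$ and $P$, which gives (2).
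\end{proof}

\subsection{Nested families of walls}

Let $u\in G$ have level $q\neq1$, and let $H'\leq H$ be a finite index subgroup containing $C$ and $uCu^{-1}$. We call $(H',u)$ {\em nested} if no two walls of
\[
\cW=\{hC,\ huC : h\in H'\}
\]
cross. Each of the two orbits in $\cW$ has a dual tree, which gives a splitting of $H'$. For a wall of level $p$, the subsets of $H$ associated with the splitting are the sets $Ep^{-1}$, where $E$ is a half-space of the wall. If two distinct walls do not cross, then they have sides with disjoint closures, so two of the associated subsets have finite intersection.

Thus for a nested pair the two splittings have intersection number zero, and so they are compatible \cite[Theorem 2.5]{SS}. This means that there is an $H'$-tree $\cR$ with edge set $\cW$ that collapses to both dual trees. Each half-space $E$ of a wall of $\cW$ corresponds to a half-tree $\cR_E$. If the wall is incident to a vertex $R\notin\cR_E$, we call $E$ {\em outward} at $R$.

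\begin{lemma}\label{lem:regions}
Let $(H',u)$ be nested.
\begin{enumerate}
\item[(1)] A proper inclusion between sides of walls of $\cW$ implies the same inclusion between half-trees.
\item[(2)] Let $R$ be a vertex and $h\in H$. Only finitely many outward half-spaces at $R$ meet $\{h,hq\}$. Exactly one does, unless $h$ is within a uniformly bounded distance of a wall at $R$.
\item[(3)] The union of the walls at a vertex is uniformly quasiconvex in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an $H'$-equivariant map $\mu$ from $H$ to the vertices of $\cR$. Let $E$ be a half-space of a wall $w\in\cW$ of level $p$. The sets $\mu^{-1}(\cR_E)$ and $Ep^{-1}$ are the preimages of one half-tree under two equivariant maps from $H$ to a dual tree. Since $H'$ has finitely many orbits in $H$, they agree outside a uniform neighborhood of $w$.

It follows that an inclusion of half-trees implies an inclusion of sides. Two half-trees are nested, or disjoint, or have disjoint complements. Only one of these relations is consistent with a given proper inclusion of sides, and (1) follows.

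If $\mu(h)=R$, then $h$ is at bounded distance from a wall at $R$, by equivariance. Otherwise $\mu(h)$ lies in exactly one outward half-tree. This gives (2).

The stabilizer of a vertex is finitely generated and has infinite index in $H$, so it is quasiconvex in $G$. It has finitely many orbits on the union of the walls at that vertex. There are finitely many orbits of vertices, and (3) follows.
\end{proof}

\begin{prop}\label{prop:nested}
Let $s\in\{s_1,s_2\}$, and let $O_+,O_-$ be disjoint $C$-invariant open neighborhoods of $Y_s,Y_{s^{-1}}$ in $\Omega$. Then there are $n\geq1$ and a nested pair $(H',u)$ with $u\in Hs^n$ such that, in the tree $\cR$, every wall adjacent to $C$ lies in $O_+$ and every wall adjacent to $uC$ lies in $uO_-$.
\end{prop}

\begin{proof}
{\em Step 1: shields.} The sets
\[
Z_\pm=\{x\in\partial H\smallsetminus\partial\ell:\pi(x)\notin O_\pm\}
\]
are $C$-cocompact and not both empty. Cover $Z_\pm$ by the $C$-translates of finitely many neighborhoods given by Lemma \ref{lem:shield}, with $e=s^{\pm1}$ and $O=O_\pm$. Apply the lemma to these neighborhoods in turn, and invert the elements obtained for $Z_-$. For $n$ in an infinite set, we get $u_1,\dots,u_m\in Hs^n$, with $m\geq1$ independent of $n$. By Lemma \ref{lem:sections}(2) they have the following properties.
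\begin{enumerate}
\item[(a)] As $n\to\infty$, $u_i^{\pm1}\to z_i^\pm\in O_\pm$, and these $2m$ points lie in distinct $C$-orbits.
\item[(b)] No wall $u_i^{\pm1}C$ crosses $C$.
\item[(c)] Each point of $Z_\pm$ lies in a {\em $\pm$-shield}. By this we mean a side of a wall $cu_i^{\pm1}C$, with $c\in C$, that is properly contained in a side of $C$.
\end{enumerate}
Call a wall $w\neq C$ of level $1$ or $s^{\pm n}$ {\em $\pm$-good} if it does not cross $C$, and either $w\subset O_\pm$ or some side of $w$ is properly contained in a $\pm$-shield. The situation is symmetric in the two signs.

{\em Step 2: a family of good walls.} Let $\cB_\pm$ be the set of walls
\[
c_0u_{i_1}^{\pm1}c_1u_{i_2}^{\mp1}c_2\cdots c_{k-1}u_{i_k}^{\epsilon}C\qquad(k\geq0,\ c_j\in C),
\]
where the exponents alternate. Let $u=u_1$, and let $B\leq H$ be the finitely generated group generated by $C$ and the sets $u_iCu_j^{-1}$. Then $\cB_+$ is the union of the $B$-orbits of $C$ and $uC$, and $\cB_-=u^{-1}\cB_+$. We claim that for large $n$, every wall of $\cB_\pm$ other than $C$ is $\pm$-good.

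Choose compact neighborhoods $P_i^\pm\subset O_\pm\smallsetminus C$ of the points $z_i^\pm$, all of whose $C$-translates are disjoint. By (B1), the set $u_i^{\pm1}(\ol G\smallsetminus P_i^\mp)$ shrinks to $z_i^\pm$ as $n\to\infty$, so we may assume that it lies in $P_i^\pm$. Write $w\in\cB_+\smallsetminus\{C\}$ as above with $k$ minimal, so that $c_j\neq1$ whenever $i_j=i_{j+1}$. By ping-pong, $w\subset c_0P_{i_1}^+\subset O_+$.

If $k$ is even, then $w$ has level $1$ and does not cross $C$. If $k=1$ we use (b). Suppose that $k\geq3$ is odd and that $w$ crosses $C$. Then a section joins some $c\in C$ to some $g\in w$. Put $b=c_0u_{i_1}c_1u_{i_2}^{-1}\in H$. By ping-pong,
\[
b^{-1}c\in u_{i_2}(\ol G\smallsetminus P_{i_2}^-)\subset P_{i_2}^+,\qquad b^{-1}g\in c_2P_{i_3}^+\neq P_{i_2}^+ .
\]
The compact set $P_{i_2}^+$ misses the closure of the union of all the other translates. So the Gromov product of $b^{-1}c$ and $b^{-1}g$ is bounded, and the section passes within a bounded distance of $b$. Since $b$ has level $1$, this happens within a bounded number of steps, so $d(b,c)$ is bounded. These bounds do not depend on $n$ or $w$. But the length of $b^{-1}c$ tends to infinity with $n$, uniformly in $w$. This proves the claim, and we now fix such an $n$.

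{\em Step 3: almost all walls are good.} We show that the walls of level $1$ or $s^n$ that are not $+$-good form finitely many $C$-orbits. Take walls $w_j=h_jqC$ in distinct $C$-orbits, with $h_j\in H$ and with $q\in\{1,s^n\}$ fixed. Apply (B2) in $H$ to the subgroups $C$ and $qCq^{-1}$. After translating by $C$ and passing to a subsequence, we have $h_j\to x\notin\partial\ell$ and $h_j^{-1}\to x'\notin q\,\partial\ell$ in $\ol H$.

By (B1), one side of $w_j$ shrinks to $x$, and so does the set $h_jqCq^{-1}$. Hence $w_j$ does not cross $C$ for large $j$, and $w_j\to\pi(x)$ in $\ol G$. If $x\in Z_+$, the shrinking side is eventually properly contained in a $+$-shield. Otherwise $\pi(x)\in O_+$, and eventually $w_j\subset O_+$. In both cases $w_j$ is $+$-good for large $j$. The same argument applies to the other sign.

{\em Step 4: passing to finite index.} The group $B$ contains the stabilizers of the walls $C$ and $uC$, and it is separable in $H$ by the theorems of M.~Hall and Scott \cite{Sc}. So any finite set of walls outside $\cB_+$ is disjoint from $\cW$ for a suitable finite index subgroup $H'\geq B$. By Steps 2 and 3, we can choose $H'$ so that every wall of $\cW\smallsetminus\{C\}$ is $+$-good and every wall of $u^{-1}\cW\smallsetminus\{C\}$ is $-$-good.

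Then $(H',u)$ is nested. The wall of each $+$-shield belongs to $\cW$. If a side of $w\in\cW$ is properly contained in that shield, then the wall of the shield separates $w$ from $C$ in $\cR$, by Lemma \ref{lem:regions}(1). So the walls adjacent to $C$ lie in $O_+$. The statement for $uC$ is symmetric.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cube}}

{\em Choice of neighborhoods.} Choose an element of $H$ whose axis $(\xi,\eta)$ in $X$ has $\xi\in S_0$ and $\eta\in S_1$. Consider the walls $w\neq C$ of level $1$ for which $\ell_w$ meets this axis. Their closures, together with $\pi(\xi)$ and $\pi(\eta)$, form a compact set $L\subset\Omega$ that misses every $Y_e$.

By (B2), there are disjoint closed $C$-invariant neighborhoods $\widehat O_e$ of the sets $Y_e$ in $\Omega$ that miss $C\cup L$. Choose open $C$-invariant neighborhoods $O_e$ of $Y_e$ whose closures in $\Omega$ lie in the interior of $\widehat O_e$. We may arrange that, for all $g\in G$ and all directions $e,e'$,
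\begin{equation}\label{eq:pingpong}
gC\subset O_e\ \text{ and }\ g^{-1}C\subset O_{e'}\quad\Longrightarrow\quad g(\ol G\smallsetminus\widehat O_{e'})\subset\widehat O_e .
\end{equation}
Indeed, this statement depends only on $CgC$, and by (B1) and (B2) it fails for only finitely many double cosets. We remove from each $O_e$ the $C$-orbit of one representative of each exception.

There is also a constant $\kappa$ such that, for $e\neq e'$, every geodesic from $\widehat O_e$ to $\widehat O_{e'}$ passes within $\kappa$ of $C$. To see this, translate the first endpoint by $C$ into a fixed compact subset of $\widehat O_e$. That subset misses the compact set $\widehat O_{e'}\cup\Lambda C$.

{\em The subgroup.} Apply Proposition \ref{prop:nested} to $s_i$ and $O_{s_i^{\pm1}}$, obtaining $n_i$, a nested pair $(H_i,u_i)$ and a tree $\cR_i$. Put $t_i=s_i^{n_i}$ and $G'=H\rtimes\langle t_1,t_2\rangle$. A {\em region} is a vertex of one of the two forests $G'\times_{H_i}\cR_i$. Each wall in $G'$ occurs exactly twice as an edge of the $i$th forest: once as a translate of the edge $C$, and once as a translate of the edge $u_iC$. We assign these occurrences the directions $s_i$ and $s_i^{-1}$. The walls adjacent to the occurrence of $gC$ with direction $e$ lie in $gO_e$.

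Form a bipartite graph by joining each region to its outward half-spaces. Every half-space in $G'$ is joined to four regions, one for each direction. Let $\cT$ be the component containing $D_0$, and let $W$ be its stabilizer in $G'$. Let $|\cT|\subset G'$ be the union of the walls of the half-spaces in $\cT$. It consists of the elements $g$ with $gD_0\in\cT$ or $gD_1\in\cT$, so it is a union of at most two $W$-orbits.

{\em Quasiconvexity.} Let $E_0,R_1,E_1,\dots,R_k,E_k$ be a path in $\cT$ without backtracking, with $k\geq1$, and let $g_jC$ be the wall of $E_j$. Let $e_j$ and $e_j'$ be the directions of $R_j$ at $E_{j-1}$ and at $E_j$. Then $e_j'\neq e_{j+1}$, and \eqref{eq:pingpong} applies to $g_{j-1}^{-1}g_j$ with the directions $e_j,e_j'$. By ping-pong,
\begin{equation}\label{eq:path}
g_kC\subset g_0\widehat O_{e_1}.
\end{equation}

For $0<j<k$, apply this to the two subpaths starting at $E_j$. We find that $g_0C\subset g_j\widehat O_{e_j'}$ and $g_kC\subset g_j\widehat O_{e_{j+1}}$. So a geodesic from a point $p_0\in g_0C$ to a point $p_k\in g_kC$ contains a point $p_j$ within $\kappa$ of $g_jC$. The segments $[p_{j-1},p_j]$ cover the geodesic, and each stays uniformly close to the walls at $R_j$ by Lemma \ref{lem:regions}(3). Thus $|\cT|$, and hence $W$, is quasiconvex in $G$. So $W$ is undistorted, and therefore quasiconvex, in $G'$.

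{\em Codimension one.} By \eqref{eq:path}, the wall of every half-space of $\cT$ other than $D_0$ lies in some $\widehat O_e$. Hence the closure of $|\cT|$ misses $\pi(\xi)$ and $\pi(\eta)$. Moreover, $D_0$ is the only half-space of level $1$ in $\cT$ whose wall separates $\xi$ from $\eta$.

For a half-space $E$, let $1_E$ be its indicator function, and let $1_E(\xi)$ be $1$ if $\xi$ lies in the corresponding side and $0$ otherwise. For $g\in G'$ of level $q$, define
\[
f(g)=\sum_{E\in\cT\text{ of level }q}\bigl(1_E(g)+1_E(\xi)\bigr)\in\ZZ/2 .
\]
A term is non-zero only if its wall contains an element near the ray $[g,\xi)$ of $X_q$. Since $|\cT|$ does not accumulate at $\pi(\xi)$, the sum is finite, and every term vanishes when $g$ is close to $\xi$ in $\ol{X_q}$. Thus $f=0$ on the elements of $H$ close to $\xi$. Similarly, $f=1$ on the elements of $H$ close to $\eta$. So $f$ takes both values arbitrarily far from $W$.

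It remains to compute the coboundary of $f$. If $a$ is a generator of $H$, then
\[
f(g)+f(ga)=\sum_{E\in\cT}\bigl(1_E(g)+1_E(ga)\bigr).
\]
Now let $R\in\cT$ be a region in a translate of $\cR_i$ by an element of level $q$. For $g$ of level $q$, put
\[
\theta_R(g)=1+\sum_{E\text{ outward at }R}\bigl|E\cap\{g,gt_i\}\bigr|\in\ZZ/2 .
\]
By Lemma \ref{lem:regions}(2), this vanishes unless $g$ is uniformly close to a wall at $R$. Taking $g$ close to $\xi$ shows that $\sum_E1_E(\xi)=1$, where $E$ runs over the outward half-spaces at $R$. Each half-space of $\cT$ of level $q$ or $qt_i$ is outward at exactly one of these regions. Therefore
\[
f(g)+f(gt_i)=\sum_R\theta_R(g).
\]

The two formulas for the coboundary do not involve $\xi$, so they are $W$-invariant. They vanish outside a bounded neighborhood of $|\cT|$. So the coboundary of $f^{-1}(0)$ consists of finitely many $W$-orbits of edges, and a subgroup of index at most two in $W$ preserves $f^{-1}(0)$. This subgroup is quasiconvex and has codimension one in $G'$. Lemma \ref{lem:onewall} completes the proof. \qed

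\section{Fibering and incoherence of large-by-free groups}\label{sec:large}

From now on, $H$ is any finitely generated group and $F$ is a non-abelian free group.

\begin{definition}
An action of $F$ on $H$ is {\em excessive} if some non-abelian subgroup of $F$ preserves a finite index subgroup $H_0\leq H$ and fixes a non-zero character of $H_0$.
\end{definition}

Equivalently, for some non-abelian $F'\leq F$, a finite index subgroup of $H\rtimes F'$ has a character that is non-zero on its intersection with $H$. So the property depends only on the map $F\to\Out(H)$.

To prove that an action is excessive, we may replace $F$ by a non-abelian subgroup, and $H$ by an invariant finite index subgroup or an invariant quotient. If $b_1(H)>0$, we may also assume that $F\to\Out(H)$ is injective, since a non-trivial kernel is non-abelian and fixes every character.

\begin{lemma}\label{lem:tree}
Let $H$ be subgroup separable. Suppose that $H\rtimes F$ acts on a tree $T$, and that $H$ acts with no global fixed point, without inversions, and with finitely generated edge stabilizers. Then the action of $F$ on $H$ is excessive.
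\end{lemma}

\begin{proof}
Replace $T$ by the minimal $H$-invariant subtree. Collapsing all but one orbit of edges gives a non-trivial splitting of $H$. If it is an HNN extension, then $H$ has a non-zero character that kills all elliptic elements. If it is an amalgam $A*_EB$, choose a finite quotient of $H$ in which $\ol E$ is proper in $\ol A$ and in $\ol B$. Then $H$ maps onto the infinite virtually free group $\ol A*_{\ol E}\ol B$.

In both cases, some characteristic finite index subgroup $H_0$ has a non-zero character that kills all its elliptic elements. This character factors through $H_1(H_0\backslash T)$. A finite index subgroup of $F$ acts trivially on the finite graph $H_0\backslash T$, and so fixes the character.
\end{proof}

\begin{prop}\label{prop:base}
Let $H$ be a non-trivial free group of finite rank, or virtually a closed hyperbolic surface group. Then every action of $F$ on $H$ is excessive.
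\end{prop}

\begin{proof}
We may assume that $F$ is a rank two subgroup of $\Out(H)$ and, in the second case, that $H$ is an orientable surface group. Suppose first that Theorem \ref{thm:admissible} applies. By Theorem \ref{thm:cube}, some $H\rtimes F'$ with $F'$ of rank two is hyperbolic and virtually special. Such a group virtually retracts onto its quasiconvex subgroups \cite{HW}. As in \cite{KW}, a virtual retraction onto an infinite cyclic subgroup of $H$ shows that the action is excessive.

If $H$ is a surface group and $F$ contains no pseudo-Anosov element, then $F$ virtually preserves a multicurve \cite{Iv}. We apply Lemma \ref{lem:tree} to the dual tree. This completes the surface case.

For $H=F_m$ we use induction on $m$, the case $m=1$ being clear. Suppose that $F$ virtually preserves the conjugacy class of a proper non-trivial free factor. Killing that factor gives a virtually invariant non-trivial free quotient of smaller rank, and we are done.

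Otherwise $F$ contains a fully irreducible element \cite[Theorem A]{HM}. By \cite[Theorem 5.4]{Uy}, either $F$ contains an atoroidal fully irreducible element, or $F$ lies in the extended mapping class group of a compact surface with one boundary component and fundamental group $H$. (For $m=2$ the latter always holds.) The first possibility was treated above. In the second, killing the square of the boundary word gives an invariant quotient of $H$. It is the group of a closed $2$-orbifold of Euler characteristic $\frac32-m<0$, so the surface case applies.
\end{proof}

A {\em limit group} is a finitely generated fully residually free group. We use three facts about a non-abelian limit group $L$.
\begin{enumerate}
\item[(L1)] $L$ is subgroup separable \cite{Wil}.
\item[(L2)] A non-trivial finitely generated normal subgroup of $L$ has finite index \cite{BH}.
\item[(L3)] If $L$ is one-ended and not a closed surface group, then it has a non-trivial canonical JSJ tree, with finitely generated abelian edge stabilizers. The action on this tree extends to $\Aut(L)$. See \cite{Sel} and \cite[Theorem 9.5]{GL}.
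\end{enumerate}

\begin{prop}\label{prop:limit}
Every action of $F$ on a non-abelian limit group $L$ is excessive.
\end{prop}

\begin{proof}
If $L$ is one-ended, apply Proposition \ref{prop:base} to surface groups, and Lemma \ref{lem:tree} with (L1) and (L3) to the rest.

Otherwise $L$ is a non-trivial free product. Both factors map onto $\ZZ$, so $L$ maps onto $\ZZ/2*\ZZ/2$. The characteristic subgroup $L_0=\ker(L\to H_1(L;\FF_2))$ has infinite cyclic image, and its finitely generated one-ended subgroups have trivial image. Killing all those subgroups gives a characteristic quotient of $L_0$. It is the free part of the Grushko decomposition, and we have just seen that it is non-trivial. Proposition \ref{prop:base} applies to it.
\end{proof}

The free quotients of a large group are usually not preserved by its automorphisms. The next lemma, which rests on the algebraic geometry over groups of \cite{BMR}, provides a substitute.

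\begin{lemma}\label{lem:limitquotient}
If a finitely generated group $H$ maps onto $F_2$, then it has a non-abelian limit group quotient that is invariant under a finite index subgroup of $\Aut(H)$.
\end{lemma}

\begin{proof}
Embed $F_2$ in $SL_2(\CC)$, and give $\Hom(H,F_2)$ the topology induced by the Zariski topology of $\Hom(H,SL_2(\CC))$. This space is Noetherian, and $\Aut(H)$ acts on it by homeomorphisms. So $\Aut(H)$ permutes its finitely many irreducible components.

Let $\mathcal X$ be a component containing an epimorphism, and put $M=\bigcap_{f\in\mathcal X}\ker f$. The stabilizer of $\mathcal X$ preserves $M$, and $H/M$ is non-abelian. For $h\notin M$, the equation $f(h)=1$ defines a proper closed subset of $\mathcal X$. Finitely many such subsets cannot cover $\mathcal X$, so $H/M$ is fully residually free.
\end{proof}

\begin{theorem}\label{thm:large}
Let a non-abelian free group $F$ act on a finitely generated large group $H$. There are a finite index subgroup $H_0\leq H$, a rank two subgroup $F'\leq F$ preserving $H_0$, and an $F'$-invariant epimorphism $H_0\to\ZZ$ whose kernel is not finitely generated. Thus $H_0\rtimes F'$ has excessive homology, algebraically fibers, and is incoherent.
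\end{theorem}

\begin{proof}
Passing to a characteristic finite index subgroup, we may assume that $H$ maps onto $F_2$. By Lemma \ref{lem:limitquotient}, a finite index subgroup of $F$ acts on a non-abelian limit group quotient $L$ of $H$. Proposition \ref{prop:limit} gives a finite index subgroup $L_0\leq L$ and an epimorphism $L_0\to\ZZ$ invariant under a rank two subgroup $F'$. Its kernel is not finitely generated, by (L2) applied to $L_0$.

Let $H_0$ be the preimage of $L_0$. The kernel of $H_0\to\ZZ$ maps onto that of $L_0\to\ZZ$, so it is not finitely generated either. Incoherence follows from Proposition \ref{prop:KW}, and fibering from \cite[Theorem 5.1]{KW}.
\end{proof}

\section{Incoherence of general $H$-by-free groups}\label{sec:main}

Suppose that $H\rtimes F$ is coherent. Then $H$ is finitely presented, and it is not large by Theorem \ref{thm:large}. Every finite index subgroup of $H$ is preserved by a finite index subgroup of $F$, so we may pass to finite index subgroups of both.

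We need two results on group rings.
\begin{enumerate}
\item[(R1)] Let a group act on a free abelian group $B$ of finite rank, and let $\Delta\leq B$ consist of the elements with finite orbit. Let $k$ be a field and $\mathfrak P$ an invariant prime ideal of $kB$ such that $B$ embeds in $kB/\mathfrak P$. Then $\mathfrak P$ is generated by $\mathfrak P\cap k\Delta$ \cite[Theorem D]{Ros}.
\item[(R2)] Let $R$ be a commutative Noetherian domain, $P$ a polycyclic group, and $M$ a finitely generated $RP$-module. Then $M[1/f]$ is free over $R[1/f]$ for some non-zero $f\in R$. This is Hall's generic freeness \cite{Hall}; see \cite[\S9.4]{MR}.
\end{enumerate}
In this section, primes on groups denote commutator subgroups.

\begin{lemma}\label{lem:metabelian}
If $H\rtimes F$ is coherent, then $H/H''$ is polycyclic.
\end{lemma}

\begin{proof}
Put $A=H/H'$ and $M=H'/H''$. Then $M$ is a finitely generated $\ZZ A$-module. We first note:
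\begin{itemize}
\item[$(\dagger)$] If $H'\leq N\leq H$ and $N$ acts trivially on a quotient module $M_1$ of $M$, then $N$ maps onto the quotient of $M_1$ by a finitely generated subgroup.
\end{itemize}
Indeed, $N$ maps onto a central extension $\Gamma$ of the finitely generated abelian group $N/H'$ by $M_1$. Write $\Gamma=M_1\Gamma_0$ with $\Gamma_0$ finitely generated. Then $\Gamma_0$ is normal and nilpotent, and $\Gamma/\Gamma_0\cong M_1/(M_1\cap\Gamma_0)$.

Suppose that $M$ is not finitely generated as a group. Then there is a minimal prime $\mathfrak p$ in its support such that $R=\ZZ A/\mathfrak p$ is not finitely generated as a group. The group $F$ permutes the finitely many minimal primes, so we may assume that it preserves $\mathfrak p$. By Nakayama's lemma, $\ol M=M/\mathfrak pM$ has positive rank over $R$, so it contains a copy of $R$.

Let $B$ be a torsion-free characteristic subgroup of finite index in the image of $A$ in $R^\times$. Let $H_0$ be its preimage in $H$, and let $S\subset R$ be the subring generated by $B$. Then $\ol M$ is a finitely generated faithful $S$-module. Let $\Delta\leq B$ consist of the elements with finite $F$-orbit.

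Suppose first that $\Delta=B$. We may assume that $F$ acts trivially on $B$. Apply Proposition \ref{prop:KW} to the coordinates of $H_0\to B$ one at a time, each restricted to the kernel of the previous ones. We find that $N=\ker(H_0\to B)$ is finitely generated. This contradicts $(\dagger)$ with $M_1=\ol M$.

Otherwise $B=\Delta\times\ZZ^d$ with $d\geq1$, since $B/\Delta$ is torsion-free. Let $k$ be the prime field of $\mathrm{Frac}(S)$, and apply (R1) to the kernel of $kB\to\mathrm{Frac}(S)$. This shows that $S$ is a Laurent polynomial ring in $d$ variables over the subring generated by $\Delta$. That subring is finitely generated, so it has a finite residue field $\FF$, say of characteristic $p$. We obtain an epimorphism $S\to\FF[t^{\pm1}]$, with kernel $\mathfrak q$ say, that sends $B$ onto a subgroup of $\FF^\times\times\langle t\rangle$ containing $t$.

By Nakayama's lemma, $M_1=\ol M/\mathfrak q\ol M$ has positive rank over $\FF[t^{\pm1}]$. So it is an infinite elementary abelian $p$-group. The preimage of $\langle t\rangle$ has finite index in $H_0$ and maps onto $\ZZ$, with a kernel $N$ that acts trivially on $M_1$. By $(\dagger)$, $H_1(N;\FF_p)$ is infinite. By Lemma \ref{lem:largeness}, $H$ is large, which is a contradiction.
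\end{proof}

The next lemma involves no action. It is of a kind familiar from the work of Groves \cite{Gro} on just-non-polycyclic groups.

\begin{lemma}\label{lem:nilpotent}
Let $\Gamma$ be a finitely generated abelian-by-nilpotent group that is not polycyclic. Then $\Gamma_0/\Gamma_0''$ is not polycyclic for some finite index subgroup $\Gamma_0$.
\end{lemma}

\begin{proof}
Let $M$ be an abelian normal subgroup with nilpotent quotient. It is a Noetherian $\Gamma/M$-module that is not finitely generated as a group. Passing to a quotient of $\Gamma$, we may assume in addition that every proper quotient module of $M$ is finitely generated as a group. Let $P$ be the image of $\Gamma$ in $\Aut(M)$. We claim that $P$ is virtually abelian.

If not, then $P'$ is infinite, so it contains an element $z$ of infinite order that is central in $P$. Let $R$ be the image of $\ZZ[z^{\pm1}]$ in $\mathrm{End}(M)$. Every non-zero $f\in R$ is injective on $M$, since otherwise both $fM\cong M/\ker f$ and $M/fM$ would be finitely generated groups. So $R$ is a domain and $M$ is torsion-free over it.

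If $M$ has finite rank $d$ over $R$, then $z^d=\det z=1$, because $z\in P'$. This is impossible. If $M$ has infinite rank, take $f$ as in (R2). The finitely generated domain $R$ has a maximal ideal $\mathfrak m$ not containing $f$, and $M/\mathfrak mM$ has infinite dimension over the finite field $R/\mathfrak m$. Hence $\mathfrak mM=0$. So $R$ is finite and $z$ has finite order, again a contradiction. This proves the claim.

Choose $\Gamma_0\geq M$ of finite index with abelian image in $P$. Then $\Gamma_0'$ centralizes $M$, so it is nilpotent. If $\Gamma_0'/\Gamma_0''$ were finitely generated, then $\Gamma_0'$ would be too, and $\Gamma$ would be polycyclic.
\end{proof}

\begin{theorem}\label{thm:main}
Let $H$ be a finitely generated normal subgroup of a group $G$, and suppose that $G/H$ contains $F_2$. If $H$ has a virtually solvable quotient that is not virtually polycyclic, then $G$ is incoherent. In particular, this holds if $H$ is large.
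\end{theorem}

\begin{proof}
The preimage of a free subgroup $F$ of $G/H$ has the form $H\rtimes F$. We prove the following claim by induction on the Hirsch length of $P$.
\begin{itemize}
\item[] If $H$ is finitely generated, $H\rtimes F$ is coherent, and $N\triangleleft H$ is $F$-invariant with $P=H/N$ polycyclic, then $N/N'$ is finitely generated.
\end{itemize}

Suppose that $P$ is virtually nilpotent. Passing to finite index, we may assume that it is nilpotent. Lemma \ref{lem:metabelian} applies to every finite index subgroup of $H$, so $H/N'$ is polycyclic by Lemma \ref{lem:nilpotent}.

Otherwise, consider the finite-dimensional representation
\[
\bigoplus_i\bigl(P^{(i)}/P^{(i+1)}\bigr)\otimes\CC
\]
of $P\rtimes F$. By the Lie--Kolchin--Mal'cev theorem, a characteristic finite index subgroup $P_0\leq P$ acts by triangular matrices. Its diagonal characters $P_0\to\CC^\times$ are its composition factors, so $F$ permutes them, and we may assume that $F$ fixes each of them. If they all had finite image, a finite index subgroup of $P$ would act unipotently on every factor of the derived series, and $P$ would be virtually nilpotent. So one of them has infinite image, and it yields an $F$-invariant epimorphism $P_0\to\ZZ$.

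Let $H_1\leq H$ be the preimage of the kernel of this epimorphism. By Proposition \ref{prop:KW}, $H_1$ is finitely generated. The group $H_1/N$ has smaller Hirsch length than $P$, and the claim follows by induction.

Applying the claim to the terms of the derived series in turn, we see that every solvable quotient of $H$ is polycyclic if $H\rtimes F$ is coherent. The same holds for every finite index subgroup of $H$, which proves the first assertion. Finally, if $H$ is large, some normal finite index subgroup $H_0$ maps onto $F_2$, and $H/H_0''$ is not virtually polycyclic.
\end{proof}

\begin{cor}\label{cor:separable}
Let $H$ be finitely generated and subgroup separable, with $b_1(H)>0$. If $H$ does not algebraically fiber, then every group $H\rtimes F_k$ with $k\geq2$ is incoherent.
\end{cor}

\begin{proof}
If $H\rtimes F_k$ is coherent, then $H$ is finitely presented and not large. Apply Lemma \ref{lem:largeness}(1) to any epimorphism $H\to\ZZ$. Separability forces $E=N$, so $H$ algebraically fibers.
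\end{proof}

\begin{cor}\label{cor:classes}
Let $H$ be a finitely generated group that is virtually solvable, hyperbolic, the fundamental group of a compact $3$-manifold, or virtually a subgroup of a finitely generated Coxeter group (for instance, virtually special). Let $k\geq2$. Then $H\rtimes F_k$ is coherent if and only if $H$ is virtually polycyclic.
\end{cor}

\begin{proof}
If $H$ is virtually polycyclic, each finitely generated subgroup of $H\rtimes F_k$ is (virtually polycyclic)-by-(finitely generated free), and so is finitely presented.

Suppose that $H$ is not virtually polycyclic. The virtually solvable case is immediate from Theorem \ref{thm:main}. In the $3$-manifold case $H$ is large, by geometrization and the work of Agol and Wise; see \cite{AFW}. In the Coxeter case $H$ is large by \cite{MV}.

Now let $H$ be non-elementary hyperbolic. If the conjugacy class of a subgroup $A\leq H$ has finite orbit under $F_k$, then $H\rtimes F_k$ contains a group $A\rtimes F_2$. We may assume that $H$ is not virtually free, since otherwise it is large. By accessibility, $H$ then has finitely many conjugacy classes of maximal one-ended subgroups, and at least one. These subgroups are hyperbolic, so we may assume that $H$ is one-ended. We may also assume that it is not virtually a surface group.

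Consider Bowditch's canonical splitting over two-ended subgroups \cite{Bow}. Some vertex group $A$ is non-elementary, since otherwise $H$ would commensurate an infinite cyclic subgroup. The conjugacy class of $A$ has finite orbit. If $A$ is hanging Fuchsian, then it is large and Theorem \ref{thm:large} applies. Otherwise $A$ is rigid, and the automorphisms of $H$ preserving $A$ have finite image in $\Out(A)$; see \cite[\S5]{Lev}. Then $A\rtimes F_2$ contains $A\times F_2$, and hence the incoherent group $F_2\times F_2$.
\end{proof}

We have not determined whether $H\rtimes F_2$ is incoherent for every finitely generated $H$ that contains $F_2$, or for every finitely generated $H$ that has a character with infinitely generated kernel. In a coherent example of either kind, $H$ would be finitely presented, and all its virtually solvable quotients would be virtually polycyclic. In the second case, Lemma \ref{lem:largeness} shows that no finite quotient of $H$ could distinguish the kernel from a certain finitely generated subgroup. For such fibers, Proposition \ref{prop:KW} still gives incoherence when the character is invariant.

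\end{document}
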